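\documentclass[11pt,fleqn]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{claim}{Claim}

\newcommand{\CCC}{\mathcal{C}}
\newcommand{\NNN}{\mathcal{N}}
\newcommand{\UUU}{\mathcal{U}}
\newcommand{\Oof}{\mathcal{O}}
\newcommand{\Mon}{\mathfrak{M}}
\newcommand{\acl}{\mathrm{acl}}
\newcommand{\dcl}{\mathrm{dcl}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\Cb}{\mathrm{Cb}}
\newcommand{\Maj}{\mathrm{Maj}}
\newcommand{\Nb}{\mathrm{Nb}}
\newcommand{\ind}[1]{\mathrel{\perp_{#1}}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{On quantifier elimination in sparse and stable graphs}
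\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove a quantifier elimination theorem for nowhere dense classes of graphs. On such a class, every first order formula is equivalent to a Boolean combination of conjunctive queries over finitely many definable relations, and these relations can be added to the graphs without destroying nowhere denseness. No auxiliary colors, orders or parameters are used. The same normal form holds on every monadically stable class, once each graph is extended by an almost linear number of canonical new vertices, its robust majority neighborhoods.

As a consequence, every monadically stable class is equational: each formula is a Boolean combination of formulas whose instances satisfy the descending chain condition. For hereditary classes of graphs, stability and equationality therefore coincide.
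\end{abstract}

\section{Introduction}\label{sec:intro}

The theory of sparse graphs of Ne\v{s}et\v{r}il and Ossona de Mendez~\cite{sparsity} has two central notions: \emph{bounded expansion}, and the more general \emph{nowhere denseness}. First order logic is tame in both settings. On a nowhere dense class it is stable~\cite{adler,podewski}, and its model checking problem can be solved in almost linear time~\cite{gks}. Pilipczuk, Siebertz and Toru\'nczyk~\cite{pst} showed that a formula with $\ell$ object variables has only $\Oof(|A|^{\ell+\epsilon})$ types over a set $A$ of parameters. Some of these results now extend far beyond sparse graphs~\cite{stable-mc,dependent-mc}.

For bounded expansion, tameness has a syntactic explanation. Dvo\v{r}\'ak, Kr\'al' and Thomas~\cite{dkt} proved that all quantifiers can be eliminated after adding suitable colors and unary functions. This describes what the definable relations are, and many questions about formulas then become questions about small subgraphs. For nowhere dense classes, Grobler et al.~\cite{grobler} showed that no elimination scheme of that kind exists. The arguments of~\cite{gks,pst} rely on locality instead. They evaluate formulas and count types, but they do not give a normal form.

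\paragraph{Summary of contribution.}
We give such a normal form. Up to Boolean combinations, all that a first order formula can say about a tuple in a nowhere dense graph is that a fixed pattern maps homomorphically onto it, in a definable expansion which is again nowhere dense. We then extend the normal form to all monadically stable classes, and deduce that these classes are equational.

\paragraph{The main result.}
Throughout, graphs may carry a fixed finite number of unary predicates, called \emph{colors}. The \emph{Gaifman graph} of a relational structure joins two distinct elements if they occur together in a tuple of some relation. A class of structures is nowhere dense if the class of their Gaifman graphs is. A \emph{conjunctive query} over formulas $\rho_1,\ldots,\rho_k$ is a formula $\exists\bar z\,(\alpha_1\wedge\ldots\wedge\alpha_m)$, where each $\alpha_j$ is an equality of variables or one of the $\rho_i$ applied to variables. We write $\rho(G)$ for the relation defined by $\rho$ in $G$.

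\begin{theorem}\label{thm:nd}
Let $\CCC$ be a nowhere dense class of graphs and let $\phi(\bar x)$ be a first order formula. Then there are first order formulas $\rho_1,\ldots,\rho_k$ such that:
\begin{enumerate}[(1)]
\item the expansions $(G,\rho_1(G),\ldots,\rho_k(G))$, for $G\in\CCC$, form a nowhere dense class; and
\item on $\CCC$, the formula $\phi$ is equivalent to a Boolean combination of conjunctive queries over $\rho_1,\ldots,\rho_k$.
\end{enumerate}
\end{theorem}

As an illustration, let $\phi(x,y)$ say that every neighbor of $x$ is a neighbor of $y$, and suppose that $\CCC$ excludes $K_{t,t}$ as a subgraph. If $x$ has degree at least $t$, then fewer than $t$ vertices $y$ satisfy $\phi(x,y)$, and we can store these pairs in a new relation $R$. For each $j<t$, we also store the tuples consisting of a vertex of degree $j$ and its neighbors in a relation $R_j$. Then $\phi(x,y)$ is equivalent to
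\[
R(x,y)\ \vee\ \bigvee_{j<t}\exists z_1\ldots\exists z_j\ \Big(R_j(x,z_1,\ldots,z_j)\wedge\bigwedge_{i\le j}E(z_i,y)\Big).
\]

The remaining quantifiers cannot be removed. In a disjoint union of many large stars of equal size, symmetry prevents a sparse definable relation from joining two leaves. So no quantifier-free formula can tell whether two leaves lie in the same star.

\paragraph{Stable classes.}
The dense counterpart of nowhere denseness is \emph{monadic stability}, introduced by Baldwin and Shelah~\cite{bs}. It asks for stability under all expansions by unary predicates. Braunfeld and Laskowski~\cite{bl-exist} proved that a hereditary class is monadically stable as soon as it is stable.

For such classes new vertices are needed. In a disjoint union of many large cliques of equal size, no sparse definable relation joins two distinct vertices, and one has to add a vertex for each clique. It turns out that one construction always suffices.

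Let $n$ be odd. For a tuple $\bar u$ of $n$ vertices of $G$, let $\Maj(\bar u)$ be the set of vertices adjacent to more than half of the entries of $\bar u$. A set $X\subseteq V(G)$ is a \emph{robust majority neighborhood} if there is a sequence $u_1,\ldots,u_{2n-1}$ of vertices, with repetitions allowed, such that $X=\Maj(\bar u)$ for every subsequence $\bar u$ of length $n$. Let $W_n(G)$ be the family of these sets. The graph $G^+$ is obtained from $G$ by adding each $X\in W_n(G)$ as a new vertex adjacent to the members of $X$, and marking the new vertices with a new color.

\begin{theorem}\label{thm:stable}
For every monadically stable class of graphs $\CCC$ there is an odd number $n$ with the following properties. For every first order formula $\phi(\bar x)$ there are first order formulas $\rho_1,\ldots,\rho_k$, in the signature of $G^+$, such that:
\begin{enumerate}[(1)]
\item the structures $(V(G^+),\rho_1(G^+),\ldots,\rho_k(G^+))$, for $G\in\CCC$, form a nowhere dense class; and
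\item there is a Boolean combination $\psi(\bar x)$ of conjunctive queries over $\rho_1,\ldots,\rho_k$ such that $G\models\phi(\bar a)$ if and only if $G^+\models\psi(\bar a)$, for all $G\in\CCC$ and all tuples $\bar a$ in $G$.
\end{enumerate}
Moreover, for every $\epsilon>0$ we have $|W_n(G)|=\Oof(|V(G)|^{1+\epsilon})$ for $G\in\CCC$.
\end{theorem}

\paragraph{Equations.}
A formula $\phi(\bar x,\bar y)$ is an \emph{equation} on $\CCC$ if there is a bound on the length of sequences $(\bar a_i,\bar b_i)$, in graphs from $\CCC$, such that $\phi(\bar a_i,\bar b_j)$ holds for all $i<j$ and $\phi(\bar a_i,\bar b_i)$ fails for all~$i$. Equivalently, strictly descending chains of intersections of instances of $\phi$ have bounded length, as they do for polynomial equations over a field. In graph theory this is called having bounded \emph{semi-ladder index}~\cite{progressive}. A class is \emph{equational} if on it every formula, with any partition of its variables, is equivalent to a Boolean combination of equations.

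This notion is due to Srour, see~\cite{pillay-srour}. Equationality implies stability, and the converse fails: free groups~\cite{sela} and certain colored pseudospaces~\cite{mpz} are stable but not equational. We show that there is no such example among hereditary graph classes.

\begin{theorem}\label{thm:eq}
Every monadically stable class of graphs is equational. Consequently, a hereditary class of graphs is stable if and only if it is equational.
\end{theorem}

In fact, a single Boolean combination works for all partitions of the variables. To our knowledge, Theorem~\ref{thm:eq} is new already for nowhere dense classes. There, Fabia\'nski et al.~\cite{progressive} showed that positive combinations of distance constraints are equations, and used this to design algorithms for domination problems.

\paragraph{The skeleton.}
All three theorems come from one object. In an infinite model of the theory of $\CCC$, join two elements if they satisfy some formula whose graph excludes a biclique. We call the resulting graph the \emph{skeleton}. It includes all sparse definable graphs at once, and it turns out to be chordal. Conjunctive queries determine the types of its cliques, and chordality lets us deduce that they also determine the convex hull of a tuple. Outside the hull, every component is attached along a clique and has many copies, so the components can be matched one by one.

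\paragraph{Related work.}
The idea that independence in a sparse graph is separation goes back to the work on superflat graphs~\cite{podewski,hms,ivanov}; its local form is the main tool of~\cite{pst}. Our only special input from model theory is the behavior of forking in monadically stable theories~\cite{bs,bl-char}. Defining types by majority votes is classical~\cite{shelah}. Ohlmann et al.~\cite{canonical} used definability of types to obtain canonical decompositions of monadically stable graphs.

Interpretations of nowhere dense classes were described in~\cite{bushes} by tree-like decompositions, which are sparse only up to factors $|V(G)|^\epsilon$. The \emph{sparsification conjecture}, see~\cite{reversal,positive}, asserts that every monadically stable class can be encoded in some nowhere dense class. It follows from Theorem~\ref{thm:stable} applied to the edge relation. Our subject, however, is the shape of the defining formulas, and this is what Theorem~\ref{thm:eq} depends on. Existential positive formulas on sparse graphs, and their connection with semi-ladders, are studied by M\"ahlmann and Siebertz~\cite{positive}.

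Our proofs use compactness, so unlike those of~\cite{pst} they give no explicit bounds on the size of the normal form. We also do not treat relations of higher arity in the original structures.

\paragraph{Organization.}
Section~\ref{sec:prelim} collects the background. In Section~\ref{sec:skeleton} we introduce the skeleton, and in Section~\ref{sec:cq} we relate conjunctive queries to its convex sets. Theorems~\ref{thm:nd}, \ref{thm:stable} and~\ref{thm:eq} are proved in Sections~\ref{sec:nd}, \ref{sec:stable} and~\ref{sec:eq}, respectively.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Graphs.}
Members of graph classes are finite and nonempty. We use the following characterization~\cite{sparsity}: a class is nowhere dense unless there is $r\ge 0$ such that, for every $t$, some graph in the class contains the $r$-subdivision of $K_t$ as a subgraph. By the bipartite Ramsey theorem, a finite union of graphs, each excluding a biclique, excludes a biclique whose size depends only on the original ones and on their number.

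We write $N[a]$ for the closed neighborhood of a vertex $a$, and $N(D)$ for the set of vertices outside $D$ with a neighbor in $D$. A graph is \emph{chordal} if it has no induced cycle of length at least~$4$. Chordal graphs, finite or not, have the following properties.
\begin{enumerate}[(C1)]
\item If two distinct neighbors of $a$ are joined by a walk whose interior avoids $N[a]$, then they are adjacent.
\item If a vertex outside an induced path is adjacent to both of its ends, then it is adjacent to the whole path.
\item If $D$ is nonempty and connected, then every finite clique $S\subseteq N(D)$ has a common neighbor in $D$.
\end{enumerate}
For (C1), a shortest such walk would otherwise form an induced cycle with $a$, and (C2) follows from (C1). For (C3), take $y\in D$ with the most neighbors in $S$, and suppose that it misses $s\in S$. A shortest path from $y$ to $s$ through $D$ is induced. By (C2), its last vertex in $D$ is adjacent to all neighbors of $y$ in $S$. It is also adjacent to $s$, a contradiction.

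\paragraph{Stability.}
Let $T$ be the set of sentences true in all graphs from $\CCC$. We call $\CCC$ \emph{monadically stable} if every expansion of every model of $T$ by unary predicates is stable. This agrees with the usual definition in terms of colorings of the finite graphs~\cite{bl-exist}. Nowhere dense classes are monadically stable~\cite{adler,podewski}, and so are hereditary stable classes~\cite{bl-exist}.

From now on $\CCC$ is monadically stable. Given an infinite model of $T$, we work in a saturated model $\Mon$ of its complete theory, of cardinality $\kappa=(2^{\aleph_0})^+$; such a model exists by stability. Its vertex set is $V$. Sets of size less than $\kappa$ are \emph{small}, and all parameter sets and submodels are small. Elementary maps between small sets extend to automorphisms.

We work with imaginaries, so $\acl$ and $\dcl$ are taken in $\Mon^{\mathrm{eq}}$. A set $C$ is \emph{closed} if it is small and $C=\acl(C)$. We identify an elementary submodel with its closure. We write $a\equiv_C b$ for equality of types over $C$, and $A\ind{C}B$ for forking independence.

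We freely use the standard properties of independence in stable theories~\cite{shelah,tz}: symmetry, monotonicity, transitivity, finite character, extension, and stationarity over closed sets. If $A\ind{C}B$, then $\acl(AC)\cap\acl(BC)=\acl(C)$. Over a model, independence means finite satisfiability. We also need the following, for a finite tuple $a$ and a closed set $C$.
\begin{enumerate}[(S1)]
\item A Morley sequence in $\tp(a/C)$ is indiscernible as a set. Each formula with parameters in the global nonforking extension of $\tp(a/C)$ holds for all but finitely many of its members.
\item The canonical base $K=\Cb(a/C)\subseteq C$ consists of the imaginaries fixed by all automorphisms that fix this global extension. We have $a\ind{K}C$, and $K\subseteq\dcl(I)$ for every infinite Morley sequence $I$ in $\tp(a/C)$.
\item For every formula $\phi$, the space of complete $\phi$-types over $\Mon$ has finite Cantor--Bendixson rank.
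\end{enumerate}

Monadic stability enters through the next statement. It combines the results of Baldwin and Shelah~\cite{bs} with the dichotomy for finitely satisfiable types, see~\cite[Theorem~1.1]{bl-char}.

\begin{fact}\label{fact:dichotomy}
A complete theory is monadically stable if and only if it is stable and the following holds. For every model $M$, all sets $A,B$ of real elements with $A\ind{M}B$, and every real element $c$, we have $Ac\ind{M}B$ or $A\ind{M}Bc$.
\end{fact}

We will pass from infinite configurations to independent elements as follows.

\begin{lemma}\label{lem:limit}
Let $M$ be a model containing finite tuples $a_i$, $b_j$ and $d_{ij}$, for $i<j<\omega$. Let $\UUU$ be a nonprincipal ultrafilter on $\omega$. Let $(a,b,d)$ satisfy every formula $\psi$ over $M$ such that
\[
\{i : \{j : \psi(a_i,b_j,d_{ij})\}\in\UUU\}\in\UUU .
\]
Then $a\ind{M}b$.
\end{lemma}
\begin{proof}
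If $\psi(a,b)$ holds, then for some $i$ the set $\{j:\psi(a_i,b_j)\}$ belongs to $\UUU$, so $\psi(a_i,b)$ holds. Thus $\tp(a/Mb)$ is finitely satisfiable in $M$.
\end{proof}

We call $(a,b,d)$ the \emph{limit} of the configuration.

\section{The skeleton}\label{sec:skeleton}

In Sections~\ref{sec:skeleton}--\ref{sec:nd} we treat two cases together. The set $P$ of \emph{points} is either $V$, or $V\cup W$, where $W=W_n(\Mon)$ for some fixed odd $n$. The members of $W$ are classes of $n$-tuples under a definable equivalence relation, so $P$ is a definable set of imaginaries. Accordingly, a formula whose free variables range over points can be read in $G$ in the first case, and in $G^+$ in the second.

\subsection{Splitting}

\begin{lemma}\label{lem:split}
Let $C$ be closed and $A\ind{C}B$. Then every small set $Z$ of points can be written as $Z_1\cup Z_2$ so that $AZ_1\ind{C}BZ_2$.
\end{lemma}
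\begin{proof}
By finite character, it suffices to add one point $z$ to one of the two sides.

Suppose first that $z\in V$. Choose a model $M\supseteq C$ with $M\ind{C}ABz$; then $A\ind{M}B$. By extension, choose a set of vertices $A'$ with $A\subseteq\dcl(A')$ and $A'\ind{MA}B$. Next choose a set of vertices $B'$ with $B\subseteq\dcl(B')$ and $B'\ind{MB}A'$. Then $A'\ind{M}B'$. By Fact~\ref{fact:dichotomy} and symmetry, we may assume that $A'z\ind{M}B'$. Hence $Az\ind{M}B$, and $Az\ind{C}M$ gives $Az\ind{C}B$.

If $z\in W$, let $u_1,\ldots,u_{2n-1}$ be a sequence witnessing this. Add these vertices to the two sides one at a time. Some side receives $n$ of them, and $z$ is definable over these.
\end{proof}

\subsection{Sparse formulas}

A parameter-free formula $\rho(\bar x)$ on points is \emph{sparse} if, for some $t$, the Gaifman graph of the relation it defines in $\Mon$ has no subgraph $K_{t,t}$. It is \emph{sparse on $\CCC$} if this holds in all graphs from $\CCC$ with the same $t$. In that case it is sparse in every model of $T$. Equality and all formulas with one free variable are sparse on $\CCC$.

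The \emph{skeleton} is the graph $\Gamma$ on $P$ in which two distinct points are adjacent if they satisfy some sparse formula with two free variables. From now on, adjacency, paths, cliques and the notation $N(\cdot)$ refer to $\Gamma$, and the original edge relation is denoted by $E$. The entries of a tuple satisfying a sparse formula form a clique.

Every clique is small. Indeed, color its edges by witnessing formulas, of which there are countably many. In a clique of size $\kappa$, the Erd\H{o}s--Rado theorem would give an infinite monochromatic clique, contradicting sparseness.

\begin{lemma}\label{lem:adj}
For distinct points $a,b$ the following conditions are equivalent:
\begin{enumerate}[(1)]
\item $a$ and $b$ are not adjacent;
\item $a\ind{M}b$ for some model $M$ with $a,b\notin M$;
\item $a\ind{C}b$ for some closed set $C$ with $a,b\notin C$.
\end{enumerate}
\end{lemma}
\begin{proof}
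Assume (1). No formula in $\tp(a,b)$ is sparse. By Ramsey's theorem and compactness, there are distinct points $a_i,b_j$, for $i,j<\omega$, with $a_ib_j\equiv ab$ for all $i,j$. Take a model containing them and apply Lemma~\ref{lem:limit}. The limit has the same type as $(a,b)$, and both its entries lie outside the model. Applying an automorphism gives (2). Clearly (2) implies (3).

Assume (3). Take points $a_i\equiv_C a$ and $b_j\equiv_C b$, for $i,j<\omega$, forming an independent family over $C$. They are distinct, and $a_ib_j\equiv ab$ by stationarity. So $(a,b)$ satisfies no sparse formula.
\end{proof}

For a small set $K$, write $\cl(K)=\acl(K)\cap P$.

\begin{lemma}\label{lem:skeleton}
The skeleton has the following properties.
\begin{enumerate}[(a)]
\item If $C$ is closed and $a\ind{C}b$, then every path from $a$ to $b$ meets $C$.
\item If $K$ is a clique, then so is $\cl(K)$.
\item $\Gamma$ is chordal.
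\end{enumerate}
\end{lemma}
\begin{proof}
(a) Suppose that a path avoids $C$, and split its interior using Lemma~\ref{lem:split}. Some two consecutive points of the path lie on different sides. They are independent over $C$, which contradicts Lemma~\ref{lem:adj}.

(b) Suppose that $a,b\in\cl(K)$ are distinct and nonadjacent. Take $M$ as in Lemma~\ref{lem:adj}, and split $K$. Since $K$ is a clique, all of $K-M$ lies on one side, say $aK\ind{M}b$. As $b\in\acl(K)$, we get $b\in M$, a contradiction.

(c) We first show that if $a,b$ are distinct and nonadjacent, then every path $Q$ between them has an interior point in $\acl(ab)$. Take $M$ as in Lemma~\ref{lem:adj}. Moving $M$ over $ab$, we may assume that $M\ind{ab}Q$. By (a), some interior point of $Q$ belongs to $M$, and hence to $\acl(ab)$.

Now suppose that there is an induced cycle of length at least $4$. Take nonadjacent points $u,v$ on it and a model $M$ with $u,v\notin M$ and $u\ind{M}v$. By (a), both arcs from $u$ to $v$ meet $M$. Let $a$ and $b$ be the first points of $M$ on the two arcs. They are distinct and nonadjacent. But the arc from $a$ to $b$ through $u$ has no interior point in $M\supseteq\acl(ab)$, a contradiction.
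\end{proof}

\begin{lemma}\label{lem:nd}
If $\rho_1,\ldots,\rho_k$ are sparse on $\CCC$, then the structures they define on the points of the graphs from $\CCC$ form a nowhere dense class.
\end{lemma}
\begin{proof}
Suppose not. By compactness, in some model of $T$ the Gaifman graph of these relations contains a subdivision of a countably infinite clique, with all paths of the same length. We may place it in a small submodel $M$ of the corresponding $\Mon$. Let $a_i$ be the principal points, and let $d_{ij}$ be the interior of the path from $a_i$ to $a_j$.

Apply Lemma~\ref{lem:limit} with $b_j=a_j$. The limit is a path in $\Gamma$ whose ends are independent over~$M$. Each element of $M$ is equal to at most one $a_i$ and occurs in at most one $d_{ij}$, so the limit path avoids $M$. This contradicts Lemma~\ref{lem:skeleton}(a).
\end{proof}

\section{Conjunctive queries and convex sets}\label{sec:cq}

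In this section, a \emph{query} is a conjunctive query over sparse formulas, with quantifiers ranging over $P$. Let $\alpha,\beta$ be small, possibly infinite, tuples of points with the same index set. Write $\alpha\preceq\beta$ if every query true of $\alpha$ is true of $\beta$, and $\alpha\approx\beta$ if $\alpha\preceq\beta\preceq\alpha$. We use two observations.
\begin{enumerate}[(Q1)]
\item If $\alpha\preceq\beta$, then for every small tuple $\gamma$ there is $\delta$ with $\alpha\gamma\preceq\beta\delta$.
\item If $\alpha\preceq\beta$ and the entries of $\alpha$ form a clique, then $\alpha\equiv\beta$. In particular, adjacent entries of $\alpha$ correspond to distinct, adjacent entries of $\beta$.
\end{enumerate}
Observation (Q1) follows from saturation, since queries are closed under conjunction and existential quantification. For (Q2), take any formula true of $\alpha$. For each pair of its variables, add as a conjunct an equality or a sparse formula satisfied by the corresponding entries. The result is sparse, so it holds of $\beta$.

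Queries cannot count in general. The next lemma shows that they can be used to match finite sets which are cliques.

\begin{lemma}\label{lem:extend}
Let $\alpha\approx\beta$, and let $w$ be a point such that the sets
\[
U=\{y:\alpha w\preceq\alpha y\}\qquad\text{and}\qquad U'=\{y:\alpha w\preceq\beta y\}
\]
are cliques. Then there is $w'$ with $\alpha w\approx\beta w'$, $w\in\acl(\alpha)$ and $w'\in\acl(\beta)$.
\end{lemma}
\begin{proof}
The sets $U$ and $U'$ are type-definable over $\alpha$ and $\beta$, respectively. They are small, so by saturation they are finite. Hence $U\subseteq\acl(\alpha)$ and $U'\subseteq\acl(\beta)$.

Applying (Q1) to an enumeration of $U$ gives a map $h\colon U\to U'$ with $\alpha y\preceq\beta h(y)$ for all $y\in U$. By (Q2), $h$ is injective. In the same way we get an injection $g\colon U'\to U$ with $\beta y\preceq\alpha g(y)$ for all $y\in U'$. Then $gh$ is a permutation of $U$, so some positive power of it is the identity. The chain
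\[
\alpha w\preceq\beta h(w)\preceq\alpha\, gh(w)\preceq\ldots
\]
therefore returns to $\alpha w$, and we can take $w'=h(w)$.
\end{proof}

Call a set $A$ of points \emph{convex} if $N(D)$ is a clique for every component $D$ of $\Gamma-A$, and $\cl(K)\subseteq A$ for every clique $K\subseteq A$.

Convexity can be tested on shortest paths. For a clique $K$, possibly empty or infinite, let $L(K)$ be the subgraph induced by the points adjacent to all of $K$. Suppose that $a,b\in L(K)$ are at finite distance at least $2$ in $L(K)$. Let $F(K,a,b)$ be the set of points that follow $a$ on shortest paths from $a$ to $b$ in $L(K)$. Any two such points are joined, through $b$, by a walk whose interior avoids $N[a]$. Hence $F(K,a,b)$ is a clique by (C1).

\begin{lemma}\label{lem:geodesic}
Suppose that $F(K,a,b)\subseteq A$ whenever $K\cup\{a,b\}\subseteq A$ and this set is defined. Then $N(D)$ is a clique for every component $D$ of $\Gamma-A$.
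\end{lemma}
\begin{proof}
Otherwise there is a path $a,y_1,\ldots,y_s,b$ with $a,b\in A$ distinct and nonadjacent, and all $y_i\notin A$. Choose such a path with $s$ minimum; it is induced. If $s=1$, then $y_1\in F(\emptyset,a,b)\subseteq A$, which is impossible. So $s\ge2$, and by minimality the neighbors of $y_1$ in $A$ form a clique.

Let $K$ be the set of points of $A$ adjacent to all of $y_1,\ldots,y_s,b$. Let $A_1$ be the set of points of $A$ adjacent to $y_1$ but not to $b$. Then $K$ is a clique and $a\in A_1\subseteq L(K)$. Each point of $A_1$ could serve as the first point of our path. So we may assume that $a$ is a point of $A_1$ closest to $b$ in $L(K)$.

Take $w\in F(K,a,b)$. Then $w\in A$, so $w\ne y_1$. The neighbors $y_1$ and $w$ of $a$ are joined, through~$b$, by a walk whose interior avoids $N[a]$. By (C1) they are adjacent. Since $w$ is closer to $b$ than $a$ is, $w\notin A_1$, so $w$ is adjacent to $b$. By (C2), $w$ is adjacent to all of $y_1,\ldots,y_s,b$. Thus $w\in K$, which contradicts $w\in L(K)$.
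\end{proof}

\begin{lemma}\label{lem:hull}
If $\bar a\approx\bar b$ are finite tuples, then there are enumerations $\alpha\approx\beta$ of countable convex sets which extend $\bar a$ and $\bar b$, respectively.
\end{lemma}
\begin{proof}
Consider bijections $f\colon A\to B$, with $A\subseteq\cl(\bar a)$ and $B\subseteq\cl(\bar b)$, that send $\bar a$ to $\bar b$ and satisfy $\alpha\approx\beta$, where $\alpha$ enumerates $A$ and $\beta=f(\alpha)$. The map $\bar a\mapsto\bar b$ is one of them. By Zorn's lemma, take a maximal $f$. The sets $A$ and $B$ are countable. By symmetry, it suffices to show that $A$ is convex. By maximality, $A$ contains every point $w$ that satisfies the hypothesis of Lemma~\ref{lem:extend}.

Let $K\subseteq A$ be a clique and $w\in\cl(K)$. By Lemma~\ref{lem:skeleton}(b), $K\cup\{w\}$ is a clique. So (Q2) gives $U\subseteq\cl(K)$ and $U'\subseteq\cl(f(K))$. Both sets are cliques, and hence $w\in A$.

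Next let $K\cup\{a,b\}\subseteq A$ and $w\in F(K,a,b)$. By (Q1) and (Q2), every walk from $a$ to $b$ in $L(K)$ gives a walk of the same length from $f(a)$ to $f(b)$ in $L(f(K))$, and conversely. So the two distances are equal. Applying (Q1) and (Q2) to a shortest path through $w$ now gives
\[
U\subseteq F(K,a,b)\qquad\text{and}\qquad U'\subseteq F(f(K),f(a),f(b)).
\]
Again both sets are cliques, so $w\in A$. Lemma~\ref{lem:geodesic} completes the proof.
\end{proof}

\section{Quantifier elimination for nowhere dense classes}\label{sec:nd}

A \emph{symmetry} is a permutation of $P$ that preserves all sparse formulas and their negations. Equivalently, it is an automorphism of $\Gamma$ whose restriction to every clique is elementary.

\begin{proposition}\label{prop:symmetry}
If $\bar a\approx\bar b$ are finite tuples, then some symmetry maps $\bar a$ to $\bar b$.
\end{proposition}
\begin{proof}
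Let $f\colon A\to B$ be the bijection of countable convex sets given by Lemma~\ref{lem:hull}. Both $f$ and its inverse are elementary on cliques. We extend $f$ to the components of $\Gamma-A$.

\begin{claim}\label{cl:copies}
Let $K$ be a clique, and let $D$ be a component of $\Gamma-K$ disjoint from $\cl(K)$. Then $D$ has $\kappa$ distinct images under automorphisms of $\Mon$ fixing $K$ pointwise.
\end{claim}
\begin{proof}
Let $C=\acl(K)$ and $u\in D$. Take a family $(u_i)_{i<\kappa}$ of realizations of $\tp(u/C)$ which is independent over $C$. Choose automorphisms $\sigma_i$ over $C$ with $\sigma_i(u)=u_i$. Each $\sigma_i(D)$ is connected and avoids $C$. By Lemma~\ref{lem:skeleton}(a), it contains no $u_j$ with $j\ne i$.
\end{proof}

Call components $D,D'$ of $\Gamma-A$ \emph{similar} if some automorphism fixing $N(D)$ pointwise maps $D$ onto $D'$. Define similarity for $\Gamma-B$ in the same way.

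Let $D$ be a component of $\Gamma-A$ and let $K=N(D)$. By convexity, Claim~\ref{cl:copies} applies to $K$ and~$D$. The images of $D$ are pairwise disjoint, so only countably many of them meet $A$. All the others are components of $\Gamma-A$. Hence every similarity class has exactly $\kappa$ members, and the same holds for $\Gamma-B$.

As $K$ is a clique, the restriction of $f$ to $K$ extends to an automorphism $\sigma$ of $\Mon$. Claim~\ref{cl:copies} applies to $f(K)$ and $\sigma(D)$. So we may choose $\sigma$ in such a way that $\sigma(D)$ avoids $B$, and then $\sigma(D)$ is a component of $\Gamma-B$. Its similarity class depends only on the class of $D$. This gives a bijection between the similarity classes of $\Gamma-A$ and those of $\Gamma-B$, whose inverse is defined in the same way from $f^{-1}$.

Corresponding classes have the same size. Therefore there is a bijection $D\mapsto D^*$ between the components of $\Gamma-A$ and of $\Gamma-B$, and there are automorphisms $\sigma_D$ that agree with $f$ on $N(D)$ and map $D$ onto $D^*$. Let $\tau$ be equal to $f$ on $A$, and to $\sigma_D$ on each $D$. Every clique is contained in $A$ or in some $D\cup N(D)$, so $\tau$ is elementary on cliques. The same holds for $\tau^{-1}$.
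\end{proof}

\begin{lemma}\label{lem:compact}
Suppose that for every infinite model of $T$, every symmetry of the corresponding $\Mon$ restricts to an automorphism of the graph $\Mon$. Then every formula $\phi(\bar x)$ on vertices is equivalent, modulo $T$, to a Boolean combination of conjunctive queries over formulas that are sparse on $\CCC$.
\end{lemma}
\begin{proof}
Let $\bar a$ and $\bar b$ be tuples of vertices, in models $M_1$ and $M_2$ of $T$, that satisfy the same such queries. By compactness, it suffices to show that they have the same type.

For a sentence $\theta$, the formula $\theta\wedge(z=z)$ is sparse on $\CCC$, and its existential closure is equivalent to $\theta$. Thus $M_1\equiv M_2$. Suppose that the Gaifman graph of a formula $\rho$ has no $K_{t,t}$ in $M_1$, and let $\theta$ be the sentence saying so. Then $\rho\wedge\theta$ is sparse on $\CCC$, and it is equivalent to $\rho$ in $M_1$ and $M_2$. So $\bar a$ and $\bar b$ agree on all queries over formulas that are sparse in $M_1$.

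If $M_1$ is finite, all formulas are sparse in it and we are done. Otherwise, realize both types in~$\Mon$. Proposition~\ref{prop:symmetry} and the assumption give an automorphism mapping one tuple to the other.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nd}]
Take $P=V$. A nowhere dense class excludes a biclique, so $E$ is sparse on~$\CCC$, and so are the colors. Hence every symmetry is an automorphism. Lemma~\ref{lem:compact} gives~(2). Applying Lemma~\ref{lem:nd} to $E$, the colors and the finitely many sparse formulas used gives~(1).
\end{proof}

\section{Majority neighborhoods}\label{sec:stable}

We now prove Theorem~\ref{thm:stable}. Here $E$ need not be sparse, and the task is to show that symmetries preserve it nonetheless.

Since $\CCC$ is stable, there is $m$ such that no model of $T$ has vertices $u_1,\ldots,u_m,v_1,\ldots,v_m$ with $E(u_i,v_j)\Leftrightarrow i\le j$. Put $n=2m-1$ and $P=V\cup W$.

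\subsection{Projections}

For $u\in V$, let $\Nb(u)=\{v\in V:E(u,v)\}$. Let $\NNN$ be the closure of $\{\Nb(u):u\in V\}$ in the product space $2^V$. This is the space of complete $E$-types over $\Mon$. Let $R(X)$ be the Cantor--Bendixson rank of $X$ in $\NNN$. It is invariant under automorphisms, and bounded by (S3).

\begin{lemma}\label{lem:codes}
We have $\NNN\subseteq W$.
\end{lemma}
\begin{proof}
Extend the $E$-type given by $X\in\NNN$ to a complete type over $\Mon$. It does not fork over some small model; let $(u_i)_{i<\omega}$ be a Morley sequence of it over that model. Fix $v\in V$. By (S1), the equivalence $E(u_i,v)\Leftrightarrow v\in X$ holds for almost all $i$.

If it failed for $m$ indices, then $v$ would have $m$ neighbors and $m$ non-neighbors, with respect to~$E$, in the sequence. By indiscernibility as a set, there would then be $v_1,\ldots,v_m$ with $E(u_i,v_j)\Leftrightarrow i\le j$ for $1\le i,j\le m$. So it fails for at most $m-1$ indices. Hence $X=\Maj(\bar u)$ for every subsequence $\bar u$ of length $n$.
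\end{proof}

For $X\in\NNN$ and a closed set $C$, the \emph{projection} $\pi_C(X)\subseteq V$ is defined by
\begin{equation}\label{eq:proj}
v\in\pi_C(X)\iff v\in X',\qquad\text{where } X'\equiv_C X \text{ and } X'\ind{C}v.
\end{equation}
By stationarity, the choice of $X'$ does not matter. If $X\in C$, then $\pi_C(X)=X$.

\begin{lemma}\label{lem:proj}
Let $X\in\NNN$ and let $C\subseteq C'$ be closed. Then:
\begin{enumerate}[(a)]
\item $\pi_C(X)\in\NNN$ and $\pi_C(X)\in\Cb(X/C)\subseteq C$;
\item if $X\notin C$, then $R(\pi_C(X))>R(X)$;
\item $\pi_C(\pi_{C'}(X))=\pi_C(X)$; and
\item if $X\ind{C}C'$, then $\pi_{C'}(X)=\pi_C(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (S1), a Morley sequence in $\tp(X/C)$ converges to $\pi_C(X)$ in $2^V$. Its members lie in $\NNN$ and have rank $R(X)$, and they are distinct if $X\notin C$. Also, $\pi_C(X)$ is determined by the global nonforking extension of $\tp(X/C)$. Together with (S2), this gives (a) and (b).

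For (c), fix $v\in V$. Take $X^*C^*\equiv_C XC'$ with $X^*C^*\ind{C}v$, and let $Z^*=\pi_{C^*}(X^*)\in C^*$. Since $X^*\ind{C^*}v$, we have $v\in X^*\Leftrightarrow v\in Z^*$. By~\eqref{eq:proj}, the two sides say that $v\in\pi_C(X)$ and that $v\in\pi_C(\pi_{C'}(X))$, respectively.

For (d), note that if $X'\equiv_{C'}X$ and $X'\ind{C'}v$, then $X'\ind{C}v$ by transitivity.
\end{proof}

The next lemma shows that the skeleton has enough edges to connect a neighborhood with its projections.

\begin{lemma}\label{lem:path}
Let $X\in\NNN$ and let $C$ be closed. Then there is a path from $X$ to $\pi_C(X)$ that meets $C$ only in its last point.
\end{lemma}
\begin{proof}
Let $Y=\pi_C(X)$. We use induction on $R(Y)-R(X)$, for all $X$ and $C$ simultaneously. We may assume that $X\notin C$ and that $X,Y$ are not adjacent. By Lemma~\ref{lem:adj}, there is a model $M$ with $X,Y\notin M$ and $X\ind{M}Y$. Moving $M$ over $XY$, we may also assume that $M\ind{XY}C$.

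\begin{claim}\label{cl:indep}
We have $X\ind{M}C$.
\end{claim}
\begin{proof}
Let $K=\Cb(X/C)$, so that $Y\in K$. Let $I$ be an infinite Morley sequence in $\tp(X/C)$. By Lemma~\ref{lem:split}, we can write $I=I_1\cup I_2$ with $XI_1\ind{M}YI_2$. If $I_1$ were infinite, then $Y\in\dcl(I_1)$ by (S2), and so $Y\in M$. Therefore $I_2$ is infinite, $K\subseteq\dcl(I_2)$, and $X\ind{M}K$.

On the other hand, $X\ind{K}C$ and $M\ind{XK}C$ give $XM\ind{K}C$, and hence $X\ind{MK}C$. The claim follows by transitivity.
\end{proof}

Let $C'=\acl(MC)$ and $Z=\pi_{C'}(X)$. By Claim~\ref{cl:indep}, we have $X\notin C'$ and $Z=\pi_M(X)\in M$. In particular $Z\ne Y$. By Lemma~\ref{lem:proj}(c) we have $\pi_C(Z)=Y$, so $Z\notin C$. Lemma~\ref{lem:proj}(b) now gives
\[
R(X)<R(Z)<R(Y).
\]
Apply the induction hypothesis to $(X,C')$ and to $(Z,C)$. The concatenation of the two paths is a walk from $X$ to $Y$ that meets $C$ only at its end.
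\end{proof}

\subsection{Recovering the edges}

Let $X\in\NNN$ and $v\in V$ be nonadjacent. Let $D$ be the component of $\Gamma-N[X]$ containing $v$, and put $S(X,v)=N(D)$. This set consists of neighbors of $X$. By (C1), $S(X,v)\cup\{X\}$ is a clique. Note that $S(X,v)$ is defined from the graph $\Gamma$ alone.

\begin{lemma}\label{lem:step}
Let $X,v$ be as above and let $C=\acl(S(X,v))$. Then $X\notin C$, and $v\in X$ if and only if $v\in\pi_C(X)$.
\end{lemma}
\begin{proof}
Write $S=S(X,v)$. Suppose that $X\in\acl(S_0)$ for a finite set $S_0\subseteq S$. By (C3), $S_0$ has a common neighbor $y\in D$. By Lemma~\ref{lem:skeleton}(b), the set $\cl(S_0y)$ is a clique. It contains $X$ and $y$, which contradicts $y\notin N[X]$. Hence $X\notin C$.

Let $C'=\acl(SX)$ and $Y=\pi_{C'}(\Nb(v))$. By Lemma~\ref{lem:skeleton}(b), we have $C'\cap P\subseteq N[X]$. In particular $v\notin C'$ and $Y\notin D$. The points $v$ and $\Nb(v)$ are adjacent, since both belong to $\cl(v)$. So Lemma~\ref{lem:path} gives a path from $v$ to $Y$ that meets $C'$ only in $Y$. This path starts in $D$ and can leave $D$ only through $S\subseteq C'$. Therefore $Y\in S\subseteq C$.

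By~\eqref{eq:proj}, for every vertex $u$ with $u\ind{C'}v$ we have
\begin{equation}\label{eq:generic}
E(u,v)\iff u\in Y.
\end{equation}
Since $X\in W\cap C'$, we can write $X=\Maj(\bar u)$ with $\bar u\ind{C'}v$. By~\eqref{eq:generic}, $v\in X$ if and only if most entries of $\bar u$ belong to $Y$.

Now take $X'\bar u'\equiv_C X\bar u$ with $X'\bar u'\ind{C}C'v$. Then $X'=\Maj(\bar u')$ and $\bar u'\ind{C'}v$. So $v\in X'$ if and only if most entries of $\bar u'$ belong to $Y$. Since $Y\in C$, the tuples $\bar u$ and $\bar u'$ have equally many entries in $Y$. Thus $v\in X\Leftrightarrow v\in X'$. By~\eqref{eq:proj}, the latter is equivalent to $v\in\pi_C(X)$.
\end{proof}

\begin{proposition}\label{prop:auto}
Every symmetry $\tau$ restricts to an automorphism of $\Mon$.
\end{proposition}
\begin{proof}
The map $\tau$ preserves the type of each point. Hence it preserves $V$, the colors, the set $\NNN$ and the rank $R$. We show that
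\[
v\in X\iff\tau(v)\in\tau(X)\qquad\text{for all }X\in\NNN\text{ and }v\in V,
\]
by downward induction on $R(X)$. If $X$ and $v$ are adjacent, this holds because $\tau$ is elementary on cliques.

Otherwise, let $S=S(X,v)$ and $Z=\pi_{\acl(S)}(X)$. Since $\tau$ is an automorphism of $\Gamma$, we have $S(\tau(X),\tau(v))=\tau(S)$. The set $S\cup\{X,Z\}\subseteq\cl(SX)$ is a clique, so on this set $\tau$ agrees with an automorphism of $\Mon$. Hence $\tau(Z)=\pi_{\acl(\tau(S))}(\tau(X))$. By Lemma~\ref{lem:step} and Lemma~\ref{lem:proj}(b), we have $R(Z)>R(X)$. Lemma~\ref{lem:step} and the induction hypothesis give
\[
v\in X\iff v\in Z\iff\tau(v)\in\tau(Z)\iff\tau(v)\in\tau(X).
\]

Finally, each pair $\{u,\Nb(u)\}$ is a clique, so $\tau(\Nb(u))=\Nb(\tau(u))$. Taking $X=\Nb(u)$ shows that $\tau$ preserves $E$ and its negation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Assertion (2) follows from Proposition~\ref{prop:auto} and Lemma~\ref{lem:compact}, and assertion (1) from Lemma~\ref{lem:nd}. It remains to bound $|W_n(G)|$.

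The models of the theory of $\CCC^+=\{G^+:G\in\CCC\}$ are the graphs $M^+$ for $M\models T$. The graph $M^+$ is interpreted in $M$ and contains it as a definable subgraph. So it is stable, and its forking relation is that of $M^{\mathrm{eq}}$. By Lemma~\ref{lem:split} and Fact~\ref{fact:dichotomy}, the class $\CCC^+$ is monadically stable.

Apply (1) and (2) to $\CCC^+$ and its edge relation. We obtain a nowhere dense class of structures in which the edge relations of the graphs $G^+$ are defined by one formula. Replace each tuple in a relation by a new vertex, joined to the entries of the tuple by edges whose colors record the relation and the positions. The resulting colored graphs $H_G$ again form a nowhere dense class. Indeed, the new vertices have bounded degree and are pairwise nonadjacent, so a large subdivided clique in $H_G$ gives one in the Gaifman graph by suppressing them.

We now use the main theorem of~\cite{pst}, which holds for graphs with colored vertices and edges. For a fixed formula $\chi(x,y)$, a nowhere dense class and $\epsilon>0$, it bounds the number of distinct sets $\{v\in A:\chi(u,v)\}$ by $\Oof(|A|^{1+\epsilon})$, for every nonempty vertex set $A$. Take for $\chi$ the formula defining the edges of $G^+$ in $H_G$, and $A=V(G)$. Distinct members of $W_n(G)$ give distinct sets, and the bound follows.
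\end{proof}

\section{Equations}\label{sec:eq}

A formula about $G^+$ whose free variables range over $V(G)$ translates into a formula about~$G$. We can therefore regard the queries of Lemma~\ref{lem:compact} as formulas of the original signature.

\begin{lemma}\label{lem:equation}
Let $Q(\bar x,\bar y)$ be a conjunctive query over formulas that are sparse on $\CCC$, with free variables ranging over vertices. Then $Q$ is an equation on $\CCC$.
\end{lemma}
\begin{proof}
Suppose not. By compactness, some model $M$ of $T$ contains tuples $(a_i,b_i)_{i<\omega}$ such that $Q(a_i,b_j)$ holds for $i<j$, and $Q(a_i,b_i)$ fails for all $i$. We may assume that $M$ is a small submodel of $\Mon$. Let $(a,b',a',b)$ be the limit of the tuples $(a_i,b_i,a_j,b_j)$ given by Lemma~\ref{lem:limit}. Then
\[
a\ind{M}b,\qquad b\equiv_M b',\qquad Q(a,b),\qquad \neg Q(a,b').
\]

Let $Z$ be the set of points used as witnesses for $Q(a,b)$. By Lemma~\ref{lem:split}, write $Z=Z_1\cup Z_2$ with $aZ_1\ind{M}bZ_2$. The sets $MaZ_1$ and $MbZ_2$ intersect in $M$. The arguments of each atom of $Q$ form a clique, so by Lemma~\ref{lem:adj} they all lie in one of these two sets.

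Let $\sigma$ be an automorphism over $M$ with $\sigma(b)=b'$. Consider the map which is the identity on $MaZ_1$ and agrees with $\sigma$ on $MbZ_2$. It preserves every atom of $Q$. So it sends the witnesses for $Q(a,b)$ to witnesses for $Q(a,b')$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eq}]
By Proposition~\ref{prop:auto} and Lemma~\ref{lem:compact}, every formula is equivalent on $\CCC$ to a Boolean combination of conjunctive queries over formulas that are sparse on $\CCC$. By Lemma~\ref{lem:equation}, each of these queries is an equation for every partition of its variables. So $\CCC$ is equational.

A hereditary stable class is monadically stable~\cite{bl-exist}, and hence equational. Conversely, equations are stable formulas, and Boolean combinations of stable formulas are stable.
\end{proof}

\begin{thebibliography}{99}

\bibitem{adler}
H.~Adler and I.~Adler.
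Interpreting nowhere dense graph classes as a classical notion of model theory.
\emph{European Journal of Combinatorics}, 36:322--330, 2014.

\bibitem{bs}
J.~T. Baldwin and S.~Shelah.
Second-order quantifiers and the complexity of theories.
\emph{Notre Dame Journal of Formal Logic}, 26(3):229--303, 1985.

\bibitem{bl-char}
S.~Braunfeld and M.~C. Laskowski.
Characterizations of monadic NIP.
\emph{Transactions of the American Mathematical Society, Series B}, 8:948--970, 2021.

\bibitem{bl-exist}
S.~Braunfeld and M.~C. Laskowski.
Existential characterizations of monadic NIP.
\emph{Communications of the American Mathematical Society}, 6:244--267, 2026.

\bibitem{stable-mc}
J.~Dreier, I.~Eleftheriadis, N.~M\"ahlmann, R.~McCarty, M.~Pilipczuk, and S.~Toru\'nczyk.
First-order model checking on monadically stable graph classes.
In \emph{FOCS 2024}, pages 21--30.

\bibitem{bushes}
J.~Dreier, J.~Gajarsk\'y, S.~Kiefer, M.~Pilipczuk, and S.~Toru\'nczyk.
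Treelike decompositions for transductions of sparse graphs.
In \emph{LICS 2022}.

\bibitem{reversal}
J.~Dreier, J.~Gajarsk\'y, and M.~Pilipczuk.
Efficient reversal of transductions of sparse graph classes.
arXiv:2601.14906, 2026.

\bibitem{dependent-mc}
J.~Dreier, N.~M\"ahlmann, and S.~Toru\'nczyk.
First-order model checking on monadically dependent graph classes.
arXiv:2611.08143, 2026.

\bibitem{dkt}
Z.~Dvo\v{r}\'ak, D.~Kr\'al', and R.~Thomas.
Testing first-order properties for subclasses of sparse graphs.
\emph{Journal of the ACM}, 60(5):36, 2013.

\bibitem{progressive}
G.~Fabia\'nski, M.~Pilipczuk, S.~Siebertz, and S.~Toru\'nczyk.
Progressive algorithms for domination and independence.
In \emph{STACS 2019}.

\bibitem{grobler}
M.~Grobler, Y.~Jiang, P.~Ossona de Mendez, S.~Siebertz, and A.~Vigny.
Discrepancy and sparsity.
\emph{Journal of Combinatorial Theory, Series B}, 2024.

\bibitem{gks}
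M.~Grohe, S.~Kreutzer, and S.~Siebertz.
Deciding first-order properties of nowhere dense graphs.
In \emph{STOC 2014}, pages 89--98.

\bibitem{hms}
H.~Herre, A.~H. Mekler, and K.~W. Smith.
Superstable graphs.
\emph{Fundamenta Mathematicae}, 118:75--79, 1983.

\bibitem{ivanov}
A.~A. Ivanov.
The structure of superflat graphs.
\emph{Fundamenta Mathematicae}, 143:107--117, 1993.

\bibitem{positive}
N.~M\"ahlmann and S.~Siebertz.
Existential positive transductions of sparse graphs.
arXiv:2601.15890, 2026.

\bibitem{mpz}
A.~Martin-Pizarro and M.~Ziegler.
Trois couleurs: a new non-equational theory.
\emph{Fundamenta Mathematicae}, 2021.

\bibitem{sparsity}
J.~Ne\v{s}et\v{r}il and P.~Ossona de Mendez.
\emph{Sparsity: Graphs, Structures, and Algorithms}.
Springer, 2012.

\bibitem{canonical}
P.~Ohlmann, M.~Pilipczuk, W.~Przybyszewski, and S.~Toru\'nczyk.
Canonical decompositions in monadically stable and bounded shrubdepth graph classes.
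In \emph{ICALP 2023}.

\bibitem{pst}
M.~Pilipczuk, S.~Siebertz, and S.~Toru\'nczyk.
On the number of types in sparse graphs.
In \emph{LICS 2018}; arXiv:1705.09336.

\bibitem{pillay-srour}
A.~Pillay and G.~Srour.
Closed sets and chain conditions in stable theories.
\emph{Journal of Symbolic Logic}, 49(4):1350--1362, 1984.

\bibitem{podewski}
K.-P. Podewski and M.~Ziegler.
Stable graphs.
\emph{Fundamenta Mathematicae}, 100(2):101--107, 1978.

\bibitem{sela}
Z.~Sela.
Free and hyperbolic groups are not equational.
Preprint, 2012.

\bibitem{shelah}
S.~Shelah.
\emph{Classification Theory and the Number of Non-Isomorphic Models}.
North-Holland, second edition, 1990.

\bibitem{tz}
K.~Tent and M.~Ziegler.
\emph{A Course in Model Theory}.
Cambridge University Press, 2012.

\end{thebibliography}
\end{document}
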